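\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\cn}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\mez{\frac{1}{2}}
\def\xN{\mathbb{N}}
\def\xR{\mathbb{R}}
\def\xT{\mathbb{T}}
\def\xZ{\mathbb{Z}}
\def\bp{\mathbf{p}}
\def\bu{\mathbf{u}}
\def\bn{\mathbf{n}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
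\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\sD{\mathsf{D}}

\title{Global exact controllability of gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a two- or three-dimensional liquid in a rectangular tank, subject to gravity and without surface tension. The control is a pressure applied to an open part of the free surface. We prove that every smooth state can be driven exactly to every other one, in any prescribed time and with no smallness assumption, if and only if the control region contains the corners of the free surface. For periodic waves, any non-empty open set is sufficient. The pressure is the sum of a smooth function and of finitely many impulses, and the Taylor sign condition holds at all times. As a consequence, every smooth wave in the tank can be produced by a flow through two opposite walls. The proof uses the nonlocality of the Dirichlet to Neumann operator, the drift of the surface particles under cyclic deformations, and the Nash--Moser theorem.
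\end{abstract}

\section{Introduction}

Let an incompressible liquid be contained in a tank with a flat bottom and vertical walls. The horizontal section of the tank is $Q=[0,L_1]$ if $d=1$ and $Q=[0,L_1]\times[0,L_2]$ if $d=2$. At time $t$ the liquid fills the domain
$$
\Omega(t)=\{(x,y)\,:\,x\in Q,\ -h<y<\eta(t,x)\}.
$$
The flow is irrotational and gravity is the only restoring force. Alazard \cite{Alazard} proved that the energy of small waves with bounded initial frequencies can be estimated from the motion of the free surface at the walls. His motivation was the wavemaker problem: which waves can be produced by acting on a small part of the boundary of the liquid? We answer this question for a pneumatic wavemaker, that is when the control is the pressure above a part of the free surface.

\subsection{The water-wave equations}

Write $\nabla=\nabla_x$. The velocity is $\nabla_{x,y}\phi$, where $\phi$ is harmonic in $\Omega(t)$ and has zero normal derivative on the bottom and on the walls. The pressure in the liquid is
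\begin{equation}\label{Pi}
\Pi=-\partial_t\phi-\mez|\nabla_{x,y}\phi|^2-gy,
\end{equation}
where $g>0$. The free surface $\Sigma(t)$ is transported by the flow, and we impose $\Pi=-P(t,x)$ on $\Sigma(t)$. The function $P$ is the control. Set
$$
\psi=\phi|_{y=\eta},\qquad G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}.
$$
In the formulation of Zakharov \cite{Zakharov} and Craig--Sulem \cite{CrSu}, the equations for $U=(\eta,\psi)$ are
\begin{equation}\label{system}
\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi=\cN(\eta,\psi)-g\eta+P,
\end{equation}
where $\cN$ is quadratic in $\psi$:
$$
\cN(\eta,\psi)=-\mez|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.
$$
The vertical and horizontal velocities at the surface are
$$
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
$$
The integral curves of $V$ will be called \emph{particles}. The Taylor coefficient $-\partial_y\Pi|_{y=\eta}$ equals
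\begin{equation}\label{taylor}
a=g+D_tB,\qquad D_t=\partial_t+V\cdot\nabla .
\end{equation}
Its positivity is the stability condition under which the Cauchy problem is solved.

As in \cite{ABZ4,Alazard}, the walls are treated by reflection. A function on $Q$ is called \emph{smooth} if it is the restriction of a $C^\infty$ function on the torus $\xT^d=\prod_j\xR/(2L_j\xZ)$ which is even in each variable. A \emph{state} is a pair $(\eta,\psi)$ of smooth real functions with
$$
\eta>-h,\qquad \int\eta\,dx=0.
$$
Two states whose potentials differ by a constant describe the same flow and are identified. The set $\cM$ of states carries the $C^\infty$ topology. Periodic states are defined in the same way, on $\xT^d$ and with no parity condition.

\begin{defi}\label{D:traj}
Let $\omega$ be an open subset of $Q$, or of $\xT^d$. A control on $[0,T]$ is a pressure
$$
P=P_0(t,x)+\sum_{i=1}^m\delta(t-t_i)\,p_i(x),\qquad 0=t_0<t_1<\dots<t_{m+1}=T,
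$$
where $P_0$ and the $p_i$ are smooth and compactly supported in $(0,T)\times\omega$ and in $\omega$, respectively. A trajectory is a solution of \eqref{system} with such a pressure, in the following sense. On each piece $[t_i,t_{i+1}]$, it is a smooth path of states which solves \eqref{system} with pressure $P_0$ and satisfies $a>0$. At the time $t_i$, $1\le i\le m$, the function $\eta$ is continuous and $\psi$ jumps by $p_i$.
\end{defi}

A trajectory is determined by its initial state and its control, and it is stable under perturbations of the initial state (Proposition~\ref{P:Cauchy}). A solution with $P=0$ is called \emph{free}.

\subsection{Controllability of water waves}

The control of the linearized equations goes back to Reid and Russell \cite{RR}; see \cite{STW} for more recent work. For the nonlinear equations with surface tension, Alazard, Baldi and Han-Kwan \cite{ABHK} proved exact controllability for small data when $d=1$. Zhu \cite{Zhu} obtained the result in any dimension under the geometric control condition. Haus and Pasquali \cite{HP} have added a variable bottom or a constant vorticity, and Wan and Yang \cite{WY} have treated hydroelastic waves.

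These nonlinear results concern small data, and they use the fact that the group velocity tends to infinity with the frequency. For gravity waves it tends to zero, like $|\xi|^{-1/2}$. Short waves on still water thus stay away from $\omega$ for as long as one likes. This is the reason why the observation time in \cite{Alazard} grows with the frequency of the data. The stabilization result of \cite{AlazardStab} is also based on the multiplier method and does not give exact controllability.

We prove that the nonlinear terms remove this obstruction, except at the vertices of $Q$. When $d=1$, these are the two points of contact between the free surface and the walls.

\begin{theo}\label{T:tank}
Let $d\in\{1,2\}$ and let $\omega$ be a non-empty relatively open subset of $Q$.

$i)$ Assume that $\omega$ contains the vertices of $Q$. For every $T>0$ and all states $U_0,U_1$, there is a trajectory on $[0,T]$ with $U(0)=U_0$ and $U(T)=U_1$.

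$ii)$ Assume that some vertex does not belong to $\omega$, and let $U_0$ be a state. For every $T>0$, the states reached from $U_0$ at time $T$ form a dense subset of $\cM$. However, the union of these sets over all $T>0$ is meagre.
\end{theo}

Without walls, no condition on $\omega$ is left.

\begin{theo}\label{T:torus}
Let $d\in\{1,2\}$, $T>0$, and let $\omega$ be a non-empty open subset of $\xT^d$. Any two periodic states are joined by a trajectory on $[0,T]$.
\end{theo}

We also obtain a boundary controllability result. It is an analogue, for potential flows with a free surface, of the theorems of Coron \cite{Coron} and Glass \cite{Glass} for the Euler equations in a fixed domain. As in these papers, no condition is imposed on the controlled part of the boundary, and the control is the trace of the solution there.

\begin{coro}\label{C:boundary}
Let $U_0,U_1$ be two states in the tank and let $T>0$. There is a potential flow on $[0,T]$ which goes from $U_0$ to $U_1$, has zero pressure on the whole free surface, satisfies $a>0$, and crosses the boundary of the tank only through the walls $\{x_1=0\}$ and $\{x_1=L_1\}$. The flow is piecewise smooth in time, and $\eta$ and $\psi$ are continuous.
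\end{coro}

Let us comment on these statements.

$(i)$ There is no restriction on the amplitude, the slope or the frequencies of the data, nor on the depth. In particular, a wave which is about to break far from $\omega$ can be brought to rest before it does.

$(ii)$ The impulses cannot be omitted from Definition~\ref{D:traj}. Indeed, the height $y(t)$ of the surface above a particle satisfies $y'=B$ and $y''=a-g>-g$. Without impulses, a trajectory issued from $(\eta_0,0)$ therefore satisfies
$$
\max\eta(T)\ge\max\eta_0-gT^2/2 ,
$$
and cannot reach the rest state in a short time unless $\eta_0=0$.

$(iii)$ The proof gives no bound on the size of the control or on the number of impulses. We do not study what can be achieved in large time without impulses, nor the case of a rigid moving paddle.

\subsection{Strategy of the proof and main formula}

Apply a large impulse $p/\eps$ supported in $\omega$, wait for a time $\eps^2$, and apply the opposite impulse. We shall see that the net effect is
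\begin{equation}\label{main}
(\eta,\psi)\longmapsto\big(\eta,\ \psi+\cN(\eta,p)\big)+O(\eps).
\end{equation}
Outside the support of $p$,
$$
\cN(\eta,p)=\frac{(G(\eta)p)^2}{2(1+|\nabla\eta|^2)} .
$$
By unique continuation, $G(\eta)p$ approximates any function away from $\omega$. Thus we can add to $\psi$ any positive function, up to a small error. The sign is no restriction, since $\psi$ is defined up to a constant. Once $\psi$ is at our disposal, we can make the surface follow any path. This gives approximate controllability.

The use of a quadratic term to create new directions of control comes from Agrachev and Sarychev \cite{AS}; see \cite{GHM} for its version in small time. Glass, Kolumb\'an and Sueur \cite{GKS} used impulsive potential flows in a related way to steer a rigid body. The density property is similar to the one proved for the fractional Laplacian in \cite{DSV,GSU}, and Runge approximation was used for the Lagrangian control of perfect fluids by Glass and Horsin \cite{GH}.

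To reach a state exactly, we use Coron's return method \cite{Coron}. Short gravity waves hardly propagate, but they are carried by the particles. We therefore look for a trajectory along which every particle visits $\omega$. Seen from the particles, $\omega$ is then a moving control region, as in \cite{CRZ}. Such a trajectory exists because a cyclic deformation of the surface displaces the particles. This is the Stokes drift, which we compute as a curvature, in the manner of \cite{SW}. Only the vertices of $Q$ cannot be moved.

Along this trajectory we solve the linearized control problem up to a smoothing operator. A difficulty is that each impulse costs half a derivative. The finitely many missing directions are recovered by prolonging the trajectory, and we conclude with the Nash--Moser theorem, whose use in control theory we take from Beauchard \cite{Beauchard}.

\subsection*{Organization of the paper}

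Section~\ref{S:2} contains the estimates for the Cauchy problem. Approximate controllability, including that of the particles, is proved in Section~\ref{S:3}. Section~\ref{S:4} is devoted to the linearized control problem. The controllability statements are proved in Section~\ref{S:5}, and the necessity of the condition on the vertices in Section~\ref{S:6}.

\section{About the Cauchy problem}\label{S:2}

\subsection{Extension to periodic functions}

We treat the three statements together. Fix $J\subset\{1,\dots,d\}$. From now on we work on $\xT^d$, and \emph{even} means even in $x_j$ for each $j\in J$. States and controls are even, and $\omega\subset\xT^d$ is a non-empty open set invariant under the corresponding reflections. The \emph{fixed components} are the sets
$$
\{x\in\xT^d\,:\,x_j=c_j\text{ for all }j\in J\},\qquad c_j\in\{0,L_j\}.
$$
If $J=\emptyset$, the only fixed component is $\xT^d$.

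\begin{theo}\label{T:gen}
Let $U_0\in\cM$ and $T>0$.

$a)$ The states reached from $U_0$ at time $T$ are dense in $\cM$.

$b)$ If $\omega$ meets every fixed component, every state is reached from $U_0$ at time $T$.

$c)$ Otherwise, the states reached from $U_0$ at some time form a meagre set.
\end{theo}

Theorems~\ref{T:tank} and~\ref{T:torus} are the cases $J=\{1,\dots,d\}$ and $J=\emptyset$. For Corollary~\ref{C:boundary}, take $J=\{1,\dots,d\}\setminus\{1\}$ and $\omega=\{L_1<x_1<2L_1\}$, and restrict the trajectory to $Q$.

The Cauchy problem was solved by Wu \cite{Wu1,Wu2} and Lannes \cite{LannesJAMS}. We follow the approach of \cite{LannesJAMS}. We include the arguments because we need the case $g=0$ and a specific form of the estimates.

\subsection{Tame estimates}

We use Hamilton's terminology \cite{Hamilton}. Our Fr\'echet spaces are obtained from $\xR$, $C^\infty(\xT^d)$ and $C^\infty(I\times\xT^d)$, where $I$ is a compact interval, by taking products, subspaces of even or mean-free functions, and spaces of bounded families. They are graded by Sobolev norms (by their suprema in the case of families). They are tame, and the norms satisfy the usual interpolation inequalities.

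\begin{theo}[from {\cite[II.3.1.1, III.1.1.1, III.1.1.3]{Hamilton}}]\label{T:NM}
Consider maps between tame Fr\'echet spaces.

$a)$ If a smooth tame family of invertible linear maps has a continuous tame family of inverses, the latter is smooth tame.

$b)$ Let $\Psi$ be a smooth tame map. If $d\Psi$ has a smooth tame family of inverses, then $\Psi$ is locally invertible, with smooth tame local inverses. If $d\Psi$ has a smooth tame family of right inverses, then $\Psi$ has a smooth tame local right inverse through each point.
\end{theo}

In $a)$, continuity follows from the tame estimate and the resolvent identity.

Our operators will depend on a parameter $\bp$ in a neighborhood of a given point of such a space. Set
$$
N_s=1+\|\bp\|_{\lceil s\rceil+r}.
$$
In a proof we may increase the integer $r$ and shrink the neighborhood finitely many times, but they never depend on $s$. We always assume that $N_0$ is bounded. By interpolation, for $i,j\in\xN$ and $s\ge j$,
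\begin{equation}\label{interp}
N_iN_j\les N_{i+j},\qquad N_j\|v\|_{H^{s-j}}\les\|v\|_{H^s}+N_s\|v\|_{L^2}.
\end{equation}
A family of linear operators $A$ is said to be \emph{of order $\mu$} if, for some $r$ and some neighborhood,
\begin{equation}\label{order}
\|Av\|_{H^s}\le C_s\big(\|v\|_{H^{s+\mu}}+N_s\|v\|_{H^r}\big)\qquad\text{for all }s\ge r .
\end{equation}
If $A$ depends on time or on other indices, the bound is required to be uniform. Orders add under composition. We use the same terminology in the scale
$$
X^s=H^s(\xT^d)\times H^{s+\mez}(\xT^d).
$$

Let $\Op S^\mu$ be the Fr\'echet space of scalar pseudo-differential operators on $\xT^d$ with symbols in $S^\mu_{1,0}$. For a time-dependent operator $A$, we denote by $\partial^\alpha A$ the result of differentiating the symbol in $(t,x)$. Thus $\partial_{x_j}A$ is the commutator $[\partial_{x_j},A]$.

\begin{defi}
A family $A\in C^\infty(I;\Op S^\mu)$, depending on $\bp$, belongs to $\cT^\mu$ if for each continuous seminorm $|\cdot|$ of $\Op S^\mu$ there are an integer $r$ and a neighborhood on which $|\partial^\alpha A(t)|\le C_\alpha N_{|\alpha|}$ for all $\alpha$ and $t$.
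\end{defi}

Multiplication by a function depending tamely on $\bp$ is in $\cT^0$. The operations of symbolic calculus are continuous bilinear maps which obey the Leibniz rule. Hence \eqref{interp} gives
$$
\cT^\mu\,\cT^{\mu'}\subset\cT^{\mu+\mu'},\qquad[\cT^\mu,\cT^{\mu'}]\subset\cT^{\mu+\mu'-1}.
$$
By iterating commutators with a cut-off function, we see that $\chi A\chi'$ belongs to every $\cT^{-n}$ when $A\in\cT^\mu$ and $\chi,\chi'$ are fixed functions with disjoint supports.

Every $A\in\cT^\mu$ is of order $\mu$. Indeed, for $\mu=0$, the Leibniz rule and the seminorm $\sup_{0\le\sigma\le1}\|\cdot\|_{H^\sigma\to H^\sigma}$ give $\|Av\|_{H^s}\les\sum_{j\le s}N_j\|v\|_{H^{s-j}}$, and \eqref{interp} applies. In general, consider $A(1-\Delta)^{-\mu/2}$.

\subsection{The Dirichlet to Neumann operator}

Let $\eta>-h$ be smooth. We recall from \cite{LannesJAMS,LannesLivre} that $G=G(\eta)$ is symmetric and nonnegative, and that $\langle(1+G)\varphi,\varphi\rangle$ is equivalent to $\|\varphi\|_{H^{1/2}}^2$. It is an isomorphism from $C^\infty/\xR$ onto the smooth functions of mean zero. Its shape derivative is
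\begin{equation}\label{shape}
dG(\eta)[\zeta]\psi=-G(B\zeta)-\cn(V\zeta).
\end{equation}
Moreover $G-\Op(\lambda)\in\Op S^0$, where
$$
\lambda=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}
$$
(see \cite[Chapter 7]{Taylor} or \cite{AM}). Homogeneous symbols are cut off near $\xi=0$.

\begin{lemm}\label{L:G}
The map $(\eta,\psi)\mapsto G(\eta)\psi$ is smooth tame, on $\xT^d$ and on $I\times\xT^d$. If $\eta$ depends tamely on $\bp$, then $G\in\cT^1$. For each $n$ there is $G_n\in\cT^{-1}$, which is a smooth tame function of $\eta$, such that $GG_n-I\in\cT^{-n}$.
\end{lemm}
\begin{proof}
Flatten the domain by $y=z+(1+z/h)\eta(x)$. The boundary value problem defining $G(\eta)$ then has coefficients which are rational in $(\eta,\nabla\eta)$. It is coercive for complex $\eta$ close in $C^1$ to a given real function $\eta_*$. For such $\eta$, the usual parametrix construction gives $A(\eta)=G(\eta)-\Op(\lambda)\in\Op S^0$, and bounds each seminorm of $A(\eta)$ in terms of finitely many derivatives of $\eta$. Also, $A(\eta)$ is holomorphic in $\eta$. By Cauchy's inequalities, for each seminorm there are $r'$ and a $C^{r'}$ neighborhood of $\eta_*$ on which
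$$
\big|d^kA(\eta)[\zeta_1,\dots,\zeta_k]\big|\le C_k\prod_{i}\|\zeta_i\|_{C^{r'}}\qquad\text{for all }k.
$$
Since $A$ commutes with translations, $\partial^\alpha A$ is a linear combination of the operators $d^kA(\eta)[\partial^{\alpha_1}\eta,\dots,\partial^{\alpha_k}\eta]$ with $\sum\alpha_i=\alpha$. Then \eqref{interp} gives $A\in\cT^0$, and so $G\in\cT^1$. The same argument applies to the derivatives of $G$ with respect to $\eta$, which proves the first assertion.

By symbolic calculus, $R=I-G\Op(1/\lambda)\in\cT^{-1}$. Take $G_n=\Op(1/\lambda)\sum_{j<n}R^j$.
\end{proof}

\subsection{The linearized equations}

Put $\cF_g(U)=(G(\eta)\psi,\cN(\eta,\psi)-g\eta)$. In the rest of this section $g$ is a real parameter. Let $U$ be any smooth function on $I\times\xT^d$ with $\eta>-h$, and define $a$ by \eqref{taylor}. To a variation $\dot U=(\zeta,\dot\psi)$ we associate the good unknown
$$
w=(\zeta,\varphi),\qquad\varphi=\dot\psi-B\zeta .
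$$
By \eqref{shape}, the first component of $d\cF_g(U)\dot U$ is $b=G\varphi-\cn(V\zeta)$, and the second is $Bb-V\cdot\nabla\varphi-(g+V\cdot\nabla B)\zeta$. Hence the equation $\partial_t\dot U-d\cF_g(U)\dot U=(f_1,f_2)$ is equivalent to $\cL w=(f_1,f_2-Bf_1)$, where
\begin{equation}\label{L}
\cL w=\big(\partial_t\zeta+\cn(V\zeta)-G\varphi,\ D_t\varphi+a\zeta\big).
\end{equation}
When $a>0$ we introduce the energies
$$
\cE(w)=\langle a\zeta,\zeta\rangle+\langle(1+G)\varphi,\varphi\rangle,\qquad
\cE_n(w)=\sum_{|\alpha|\le n}N_{n-|\alpha|}^2\,\cE(\partial_x^\alpha w).
$$
By \eqref{interp}, $\cE_n(w)^{1/2}$ is equivalent to $\|w\|_{X^n}+N_n\|w\|_{X^0}$.

\begin{prop}\label{P:linear}
Assume that $(U,g)$ is a smooth tame function of $\bp$ and that $a>0$. For all $n\in\xN$,
\begin{equation}\label{energy}
\Big|\frac{d}{dt}\cE_n(w)\Big|\le C_n\big(\cE_n(w)+\cE_n(\cL w)\big).
\end{equation}
The Cauchy problem for $\cL$ has a unique smooth solution, which is a smooth tame function of $\bp$, of the initial value and of the source. The propagator $S(t,t')$, which maps $w(t')$ to $w(t)$ when $\cL w=0$, is of order $0$ in the scale $X^s$.

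For $0\le s\le3$, the norm of $S(t,t')$ on $X^s$ is bounded in terms of $g$, the length of $I$, lower bounds for $a$ and $h+\eta$, and finitely many derivatives of $U$.
\end{prop}
\begin{proof}
In the derivative of $\cE(w)$, the two terms $\pm2\langle a\zeta,G\varphi\rangle$ cancel. The symmetric parts of $aV\cdot\nabla$ and of $(1+G)V\cdot\nabla$ have orders $0$ and $1$, and $\partial_tG$ has order $1$. This gives \eqref{energy} for $n=0$.

Next, $[\partial_x^\alpha,\cL]$ is a linear combination of the operators $(\partial_x^\beta\cL)\partial_x^{\alpha-\beta}$ with $0<\beta\le\alpha$. After increasing $r$, the norm of $\partial_x^\beta\cL$ from $X^1$ to $X^0$ is $O(N_{|\beta|-1})$. With $j=|\alpha|-|\beta|+1\le n$, we have
$$
N_{n-|\alpha|}N_{|\beta|-1}\|w\|_{X^j}\les N_{n-j}\|w\|_{X^j}\les\cE_n(w)^{1/2}.
$$
This proves \eqref{energy}. The upper bound is uniform if one adds a small viscosity $-\nu\Delta$ to both equations, which gives existence for positive times. Negative times are treated in the same way.

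Gronwall's lemma yields $\|S(t,t')w\|_{X^n}\les\|w\|_{X^n}+N_n\|w\|_{X^0}$. The right-hand side is equivalent to a weighted $\ell^2$ norm of the Fourier coefficients. Interpolation between $0$ and $n=\lceil s\rceil$ gives the same bound for real $s\ge0$. The last assertion follows from the same computation with $n=3$. Finally, time derivatives are estimated from the equation, each at the cost of one space derivative. The solution operator is thus tame, and it is smooth by Theorem~\ref{T:NM}$\,a)$.
\end{proof}

\subsection{The nonlinear equations}

\begin{prop}\label{P:Cauchy}
$i)$ Let $U$ be a smooth solution of $\partial_tU=\cF_g(U)+f$ on $I\ni0$, with $a>0$. It is the only smooth solution with these data. For all data close to $(U(0),f,g)$ there is a solution on $I$ with $a>0$, and it is a smooth tame function of the data.

$ii)$ Let $U_0$ be smooth, with $\eta_0>-h$. Assume that $g>0$, or that $g=0$ and $\psi_0$ is not constant. Then there is a free solution near $t=0$ with $U(0)=U_0$ and $a>0$.
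\end{prop}
\begin{proof}
$i)$ Apply Theorem~\ref{T:NM}$\,b)$ and Proposition~\ref{P:linear} to the map
$$
(U,g)\mapsto\big(U(0),\ \partial_tU-\cF_g(U),\ g\big).
$$
The difference $\dot U$ of two smooth solutions solves the linearized equation, up to an error which is $O(\|\dot U\|_{H^r}^2)$ in $X^0$ for some $r$. By interpolation this is $O(\|\dot U\|_{L^2})$, and uniqueness follows from \eqref{energy}.

$ii)$ By Borel's lemma there is a smooth $U$, with $U(0)=U_0$, such that $f=\partial_tU-\cF_g(U)$ vanishes to infinite order at $t=0$. We recall the argument of \cite{Wu2,LannesJAMS} showing that $a(0)>0$. At $t=0$, the function \eqref{Pi} satisfies
$$
\Delta_{x,y}\Pi=-|\nabla_{x,y}^2\phi|^2,\qquad\Pi|_{y=\eta}=0,\qquad-\partial_y\Pi|_{y=-h}=g\ge0 .
$$
It is not constant under our assumptions. By Hopf's lemma its minimum is attained only on the free surface, and $a=-\partial_y\Pi>0$ there. So $a>0$ on a small interval. Since $f$ is a limit in $C^\infty$ of functions vanishing near $t=0$, the result follows from $i)$.
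\end{proof}

By uniqueness, even data give even solutions. The mean of $\eta$ is conserved by \eqref{system}. We now return to a fixed $g>0$, write $\cF=\cF_g$, and denote the free flow by $\Phi_t$.

\section{Approximate controllability}\label{S:3}

\subsection{A density lemma}

\begin{lemm}\label{L:dense}
Let $\eta>-h$ and $f>0$ be smooth and even. Then $f$ is a limit in $C^\infty(\xT^d)$ of functions $\cN(\eta,p)+q$, where $p,q\in C_c^\infty(\omega)$ are even.
\end{lemm}
\begin{proof}
Take a non-empty symmetric open set $\omega_0\Subset\omega$ and an even $\chi\in C_c^\infty(\omega)$ equal to $1$ on $\omega_0$. We claim that, for every smooth $k$, the function $(1-\chi)k$ is a limit of functions $(1-\chi)Gp$ with $p\in C_c^\infty(\omega_0)$.

Let $\ell$ be a distribution which annihilates all the latter functions. Then $u=(1-\chi)\ell$ satisfies $u=0$ and $Gu=0$ in $\omega_0$. The harmonic extension of $u$ is smooth up to the part of the surface above $\omega_0$, and its Cauchy data vanish there. It is therefore zero, and so is $u$. Thus $\ell$ annihilates $(1-\chi)k$, and the claim follows from the Hahn--Banach theorem.

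Apply the claim to $k=(2f(1+|\nabla\eta|^2))^{1/2}$. By averaging over the reflections, we can take $p$ even. With $q=(1-(1-\chi)^2)(f-\cN(\eta,p))$, which is supported in $\omega$, we get
$$
\cN(\eta,p)+q-f=\frac{((1-\chi)Gp)^2-((1-\chi)k)^2}{2(1+|\nabla\eta|^2)} .
$$
The right-hand side can be made arbitrarily small in $C^\infty$.
\end{proof}

\subsection{Control of the potential}

To keep track of the particles, we consider triples $Z=(\eta,\psi,Y)$, where $Y\colon\xT^d\to\xT^d$ is continuous and evolves by $\partial_tY=V(t,Y)$. We use the uniform topology for $Y$. Let $\cR_T(Z)$ be the closure of the set of triples reached from $Z$ by a trajectory of duration less than $T$, and let
$$
\cR(Z)=\bigcap_{T>0}\cR_T(Z).
$$

\begin{lemm}\label{L:chain}
Assume that $Z_{i+1}\in\cR_{T_i}(Z_i)$ for $0\le i<n$, and let $\cO_i$ be a neighborhood of $Z_i$. There is a trajectory issued from $Z_0$, of duration less than $\sum T_i$, which visits $\cO_1,\dots,\cO_n$ in turn and ends in $\cO_n$. In particular $Z_n\in\cR_{\sum T_i}(Z_0)$.
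\end{lemm}
\begin{proof}
Choose a control steering $Z_{n-1}$ to the interior of $\cO_n$. By Proposition~\ref{P:Cauchy}$\,i)$, applied on each piece, the same control works for all points of a neighborhood of $Z_{n-1}$. Shrink $\cO_{n-1}$ accordingly and argue by induction.
\end{proof}

\begin{prop}\label{P:psi}
For any two states $(\eta,\psi)$, $(\eta,\psi')$ with the same surface and any $Y$, one has $(\eta,\psi',Y)\in\cR(\eta,\psi,Y)$.
\end{prop}
\begin{proof}
If $\psi'-\psi\in C_c^\infty(\omega)$, it suffices to use one impulse, preceded and followed by short free evolutions.

We now prove \eqref{main}. Let $p\in C_c^\infty(\omega)$ be even and not constant. Consider the problem
$$
\partial_\sigma U^\eps=\cF_{\eps^2g}(U^\eps),\qquad U^\eps(0)=(\eta,p+\eps\psi).
$$
For $\eps=0$, it has a solution with $a>0$ on some interval $[0,\sigma_0]$, by Proposition~\ref{P:Cauchy}$\,ii)$. By part $i)$, the solution $U^\eps=(\eta^\eps,\psi^\eps)$ exists on $[0,\sigma_0]$ for small $\eps$, and it is smooth in $(\eps,\sigma,x)$. Taylor's formula gives, in $C^\infty$,
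$$
\eta^\eps(\eps)=\eta+O(\eps),\qquad\psi^\eps(\eps)=p+\eps\psi+\eps\cN(\eta,p)+O(\eps^2).
$$
Since $\cN$ is quadratic in $\psi$, we have for $\eps>0$
$$
\Phi_t(\eta,\psi+p/\eps)=\big(\eta^\eps(t/\eps),\ \eps^{-1}\psi^\eps(t/\eps)\big).
$$
Therefore
$$
\Phi_{\eps^2}(\eta,\psi+p/\eps)=\big(\eta,\ \psi+p/\eps+\cN(\eta,p)\big)+O(\eps).
$$
On $[0,\eps^2]$ the velocity is $O(1/\eps)$, so the particles move by $O(\eps)$. Apply the impulse $p/\eps$ before this evolution and the impulse $q-p/\eps$ after it, and let $\eps\to0$. By Lemma~\ref{L:chain},
$$
(\eta,\psi+\cN(\eta,p)+q,Y)\in\cR(\eta,\psi,Y)
$$
for all even $q\in C_c^\infty(\omega)$. This also holds for constant $p$, since then $\cN(\eta,p)=0$. The set $\cR(\eta,\psi,Y)$ is closed, and we may assume that $\psi'-\psi>0$ by adding a constant. Lemma~\ref{L:dense} concludes the proof.
\end{proof}

\subsection{Control of the surface}

Let $\eta_*(t)>-h$, $0\le t\le T$, be a smooth path of even surfaces of mean zero. Set $\psi_*=G(\eta_*)^{-1}\partial_t\eta_*$, with mean zero, and $U_*=(\eta_*,\psi_*)$. Let $\Theta$ be the flow of the associated velocity $V$ between the times $0$ and $T$. Since $V$ is linear in $\partial_t\eta_*$, the diffeomorphism $\Theta$ does not depend on the parametrization of the path, and the reversed path gives $\Theta^{-1}$. We call $\Theta$ the \emph{displacement} along the path.

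\begin{prop}\label{P:eta}
For all smooth even $\psi,\psi'$ and all $Y$,
$$
(\eta_*(T),\psi',\Theta\circ Y)\in\cR(\eta_*(0),\psi,Y).
$$
\end{prop}

The idea is to alternate short free evolutions with corrections of $\psi$. A correction loses derivatives in general, and the number of corrections tends to infinity. We therefore choose them all at once, by the Nash--Moser theorem.

\begin{proof}
\emph{Step 1: a discrete problem.} By Proposition~\ref{P:Cauchy} and compactness, there is $\delta_0>0$ such that $\Phi_t(U)$ is defined and smooth tame for $0\le t\le\delta_0$ and $U$ near $U_*([0,T])$. Its first component is $\eta+tA(t,U)$, where $A$ is smooth tame and $A(0,U)=G(\eta)\psi$.

Consider the pairs of integers $(n,k)$ with $n\ge T/\delta_0$ and $0\le k<n$, and write $\delta=T/n$. Let $\bu=(u_{n,k})$ be a bounded family of pairs of smooth even functions. For $\bu$ near $0$, define
$$
U_{n,k}=U_*(k\delta)+\delta\sum_{j<k}u_{n,j}\quad(0\le k\le n),\qquad
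\Psi(\bu)_{n,k}=\frac{\eta_{n,k+1}-\eta_{n,k}}{\delta}-A(\delta,U_{n,k}).
$$
The equation $\Psi(\bu)_{n,k}=0$ means that $\Phi_\delta(U_{n,k})$ and $U_{n,k+1}$ have the same surface. The map $\Psi$ is smooth tame between spaces of bounded families. Indeed, bounded subsets of $C^\infty$ are relatively compact, so the estimates for $A$ and its derivatives are uniform in $(n,k)$. Moreover,
\begin{equation}\label{consistent}
\Psi(0)_{n,k}=O(1/n)\quad\text{in every Sobolev norm.}
\end{equation}

\emph{Step 2: a right inverse of $d\Psi$.} The parameter is $\bp=\bu$, and we omit the index $n$. Let $B_k$ be the vertical velocity of $U_k$, and let $S_k$ be the propagator of $\cL$ along $t\mapsto\Phi_t(U_k)$. We look for variations of the form $\dot U_k=(\zeta_k,B_k\zeta_k)$, whose good unknown is $(\zeta_k,0)$. The equation $d\Psi(\bu)\dot\bu=(f_k)$ becomes
\begin{equation}\label{recursion}
\zeta_0=0,\qquad\zeta_{k+1}=\pi_1S_k(\delta,0)(\zeta_k,0)+\delta f_k,
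\end{equation}
where $\pi_1$ is the projection on the first component.

Fix $s\in\xN$, and let $e_k=\cE_s(\zeta_k,0)^{1/2}$, computed with the Taylor coefficient of the free solution at $U_k$. By \eqref{energy}, the operator $S_k(\delta,0)$ multiplies the energy by at most $1+C_s\delta$. Replacing the second component by $0$ decreases the energy. Along a free solution, $a$ is a smooth function of the state, and $\Phi_\delta(U_k)-U_{k+1}=O(\delta)$. So the change of coefficient from $\Phi_\delta(U_k)$ to $U_{k+1}$ costs another factor $1+C\delta$. We obtain
$$
e_{k+1}\le(1+C_s\delta)e_k+C_s\delta\big(\|f_k\|_{H^s}+N_s\|f_k\|_{L^2}\big).
$$
Since $n\delta=T$, it follows that, uniformly in $n$,
$$
\sup_k\|\zeta_k\|_{H^s}\les\sup_k\|f_k\|_{H^s}+N_s\sup_k\|f_k\|_{L^2}.
$$
The quotients $z_k=(\zeta_{k+1}-\zeta_k)/\delta=f_k+d_UA(\delta,U_k)\dot U_k$ then satisfy a tame estimate as well. By Theorem~\ref{T:NM}$\,a)$, the map $(\bu,f)\mapsto z$ is smooth tame. Finally, $(B_{k+1}-B_k)/\delta$ is a smooth tame function of $\bu$, by the mean value formula. Hence $\dot u_k=(\dot U_{k+1}-\dot U_k)/\delta$ defines a smooth tame right inverse of $d\Psi$.

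\emph{Step 3: conclusion.} By Theorem~\ref{T:NM}$\,b)$, the image by $\Psi$ of any neighborhood of $0$ is a neighborhood of $\Psi(0)$. By \eqref{consistent}, it contains a family which vanishes for all large $n$. We can therefore find $\bu$ arbitrarily small and $n$ arbitrarily large such that $\Psi(\bu)_{n,k}=0$ for all $k$.

The function equal to $\Phi_{t-k\delta}(U_{n,k})$ on $[k\delta,(k+1)\delta)$ is then uniformly close to $U_*$ in $C^\infty(\xT^d)$. Its particle flow at time $T$ is close to $\Theta$. Only its potential jumps, and each jump can be realized by Proposition~\ref{P:psi}. Lemma~\ref{L:chain} gives
$$
(\eta_*(T),\psi',\Theta\circ Y)\in\cR_{2T}(\eta_*(0),\psi,Y).
$$
By reparametrizing the path, we can take $T$ as small as we like.
\end{proof}

\subsection{Control of the particles}

The displacements along loops based at the flat surface form a group of diffeomorphisms of $\xT^d$, which we denote by $\Gamma$.

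\begin{lemm}\label{L:drift}
Let $d=1$ and $J=\{1\}$. Then $\Gamma$ acts transitively on $(0,L_1)$.
\end{lemm}
\begin{proof}
After a dilation, which changes $h$, we may assume that $L_1=\pi$. The velocities are odd, so $\Gamma$ preserves $(0,\pi)$. Let $W(\eta)f$ be the horizontal velocity of the state $(\eta,G(\eta)^{-1}f)$. Since $G(0)=|D_x|\tanh(h|D_x|)$, for $f_n=\cos nx$ we have
$$
W_n:=W(0)f_n=-c_n\sin nx,\qquad c_n=\coth(nh).
$$
Differentiate the relations $G(\eta)\psi=f$ and $V=\psi'-B\eta'$ at $\eta=0$, where $B=f$. Using \eqref{shape}, we get
$$
dW(0)[\zeta]f=\zeta f'+\partial_xG(0)^{-1}\partial_x\big(\zeta\,W(0)f\big).
$$
Consider the surfaces $\eta=\sigma_1f_1+\sigma_2f_2$, and let $(\sigma_1,\sigma_2)$ run along the boundary of $[0,\delta]^2$. This loop sends $x$ to $x+\delta^2R(x)+O(\delta^3)$, where $R\,\partial_x$ is the Lie bracket at $\sigma=0$ of the vector fields $\partial_{\sigma_i}+(W(\eta)f_i)\partial_x$. That is,
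$$
R=(f_1f_2'-f_2f_1')+\partial_xG(0)^{-1}\partial_x(f_1W_2-f_2W_1)+(W_1W_2'-W_2W_1').
$$
The three terms are, in this order,
\begin{gather*}
-\tfrac32\sin x-\tfrac12\sin3x,\qquad
\tfrac12c_1(c_1+c_2)\sin x-\tfrac32c_3(c_1-c_2)\sin3x,\\
-\tfrac32c_1c_2\sin x+\tfrac12c_1c_2\sin3x .
\end{gather*}
Since $c_2=(c_1^2+1)/(2c_1)$ and $c_3=c_1(c_1^2+3)/(3c_1^2+1)$, we find
$$
R(x)=-2(\sin x+\nu\sin3x),\qquad\nu=\frac{c_1^2-1}{3c_1^2+1}\in\Big(0,\frac13\Big).
$$
As $|\sin3x|\le3|\sin x|$, the function $R$ does not vanish on $(0,\pi)$. These loops depend continuously on $\delta$, and their inverses move $x$ in the opposite direction. Hence every orbit in $(0,\pi)$ is open. By connectedness there is only one.
\end{proof}

We say that a trajectory is \emph{sweeping} if every particle lies in $\omega$ at some time.

\begin{prop}\label{P:sweep}
If $\omega$ meets every fixed component, there are sweeping trajectories of arbitrarily short duration.
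\end{prop}
\begin{proof}
A loop of surfaces depending only on $x_j$ moves only the coordinate $x_j$. If $j\in J$, Lemma~\ref{L:drift} allows us to bring $x_j$ arbitrarily close to $0$, unless $x_j=L_j$. If $j\notin J$, we may also translate the loops, and $x_j$ can be brought anywhere. So the closure of each orbit of $\Gamma$ contains a fixed component. Since $\omega$ is open, each orbit meets $\omega$.

By compactness, there are compact sets $K_1,\dots,K_n$ covering $\xT^d$ and $\Theta_1,\dots,\Theta_n\in\Gamma$ such that $\Theta_i(K_i)\subset\omega$. These inclusions persist under uniformly small perturbations of the $\Theta_i$. Set $\Theta_0=\mathrm{id}$ and $Z_i=(0,0,\Theta_i)$. Proposition~\ref{P:eta} gives $Z_{i+1}\in\cR(Z_i)$, and we conclude by Lemma~\ref{L:chain}.
\end{proof}

\section{The linearized control problem}\label{S:4}

Let $\gamma$ be a sweeping trajectory on $[0,T]$, with $m$ impulses. We consider the nearby solutions with the same impulses. The parameter $\bp$ consists of the initial value and of the smooth part of the pressure. By Proposition~\ref{P:Cauchy}, each piece of the solution is a smooth tame function of $\bp$. In this section we do not identify potentials which differ by a constant.

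A solution $\dot U$ of the linearized equations is continuous at the impulses. Since $B$ has a jump $[B]$, the good unknown changes by
\begin{equation}\label{jump}
(\zeta,\varphi)\mapsto(\zeta,\varphi-[B]\zeta).
\end{equation}
This operator and its inverse are of order $1/2$ in the scale $X^s$. We include them in the propagator $S(t,t')$, which is now of order $m/2$.

Let $E$ be the space of smooth even pairs whose first component has mean zero. Let $\cD(\gamma)$ be the space of even functions in $C_c^\infty((0,T)\times\omega)$ which vanish near the times of the impulses. A variation $P\in\cD(\gamma)$ of the pressure produces at time $T$ the good unknown
$$
\int_0^TS(T,t)(0,P(t))\,dt\in E .
$$

\subsection{High frequencies}

The following lemma expresses that high frequencies follow the particles. The gain in regularity can be made larger than the loss due to the impulses.

\begin{lemm}\label{L:prop}
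Let $\rho,\chi_T\in C^\infty(\xT^d)$ satisfy $\rho\chi_T=0$. Let $\chi$ solve $D_t\chi=0$ with $\chi(T)=\chi_T$. For every $n\in\xN$, the operator $\chi(t)^nS(t,T)\rho$ is of order $(m-n)/2$.
\end{lemm}
\begin{proof}
On each piece, $\chi$ depends tamely on $\bp$. Hence the iterated commutator $\ad_\chi^iG$ belongs to $\cT^{1-i}$. If $\cL w=0$, then
\begin{equation}\label{comm}
\cL(\chi^nw)=\big([\chi^n,G]\varphi,0\big)=\sum_{i=1}^n\binom ni\big((\ad^i_\chi G)\,\chi^{n-i}\varphi,\,0\big).
\end{equation}
In the scale $X^s$, the operator $(\zeta,\varphi)\mapsto((\ad_\chi^iG)\varphi,0)$ is of order $\mez-i\le-\frac i2$.

Assume that, at the right endpoint of a piece, $\chi^nS(\cdot,T)\rho$ is of order $(k-n)/2$ for all $n$. By Duhamel's formula, Proposition~\ref{P:linear}, \eqref{comm} and induction on $n$, the same holds on the whole piece. The operator \eqref{jump} commutes with $\chi$, so crossing an impulse replaces $k$ by $k+1$. At time $T$ the assumption holds with $k=0$, because $\chi_T^n\rho=0$ for $n\ge1$.
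\end{proof}

\begin{prop}\label{P:param}
There is a smooth tame family of linear maps $\cC\colon E\to C^\infty([0,T]\times\xT^d)$, whose values belong to $\cD(\gamma)$ and are supported in a fixed compact subset of $(0,T)\times\omega$, such that
$$
\int_0^TS(T,t)\big(0,(\cC w)(t)\big)\,dt=w+Kw,
$$
where $K\colon E\to E$ is of order $-1$.
\end{prop}
\begin{proof}
Set $n=2m+2$. We first ignore parity.

Since $\gamma$ is sweeping, by compactness there are open sets $\mathcal W_j$ covering $\xT^d$, finite in number, an open set $\omega_0\Subset\omega$, and compact intervals $I_j\subset(0,T)$ of positive length containing no impulse, with the following property. The particles which are in $\overline{\mathcal W_j}$ at time $T$ are in $\omega_0$ during $I_j$. This remains true for nearby $\bp$.

Let $(\rho_j)$ be a partition of unity subordinate to $(\mathcal W_j)$. Take $\theta_j\in C_c^\infty(\xR)$ supported in $I_j$, with integral $1$. Take $\vartheta_0,\vartheta_1\in C_c^\infty(\omega)$ such that $\vartheta_0=1$ on $\omega_0$ and $\vartheta_1=1$ near $\supp\vartheta_0$.

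\emph{A source in both equations.} Given $w$, put
$$
f(t)=(f_1,f_2)(t)=\vartheta_0\sum_j\theta_j(t)\,S(t,T)\rho_jw .
$$
Then
$$
\int_0^TS(T,t)f(t)\,dt=w-\sum_j\int_0^T\theta_j(t)\,S(T,t)(1-\vartheta_0)S(t,T)\rho_jw\,dt .
$$
Apply Lemma~\ref{L:prop} to $\rho_j$, with $\chi_T=1$ outside $\mathcal W_j$. For $t\in I_j$ we have $\chi(t)=1$ outside $\omega_0$, so that $1-\vartheta_0=(1-\vartheta_0)\chi(t)^n$. The last sum is therefore of order $m/2+(m-n)/2=-1$.

\emph{Elimination of the first component.} With $G_n$ as in Lemma~\ref{L:G}, set
$$
\varphi_1=\vartheta_1G_nf_1,\qquad\cC w=f_2+D_t\varphi_1 .
$$
These functions are supported in $(\bigcup I_j)\times\supp\vartheta_1$. By \eqref{L},
$$
(0,\cC w)=f+\cL(0,\varphi_1)-(f_1-G\varphi_1,0).
$$
Apply $S(T,t)$ and integrate. The second term gives $0$, since $\varphi_1$ vanishes near the endpoints of the pieces. For the third, observe that
$$
(I-G\vartheta_1G_n)\vartheta_0=(I-GG_n)\vartheta_0+G(1-\vartheta_1)G_n\vartheta_0\in\cT^{-n}.
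$$
Its contribution is thus of order $m-n\le-1$.

The map $\cC$ is a composition of smooth tame maps. Finally, replace $\cC w$ by its even part. The propagator commutes with the reflections, so the conclusion is preserved for $w\in E$.
\end{proof}

Let $E^s$ be the closure of $E$ in $X^s$, with $s$ large. On $E^s$, the operator $I+K$ is Fredholm of index $0$, and $w$ is smooth whenever $(I+K)w$ is. Therefore $(I+K)E$ is closed in $E$, and its codimension is finite and equal to $\dim\ker(I+K)$.

\subsection{The missing directions}

Fix $T_0>T$. A \emph{continuation} is a trajectory $\gamma'$ on $[0,T']$, with $T\le T'<T_0$, which coincides with $\gamma$ on $[0,T]$. We pull back to time $T$ the space reached by the equations linearized along $\gamma'$:
$$
\cV(\gamma')=\Big\{\int_0^{T'}S(T,t)(0,P(t))\,dt\ :\ P\in\cD(\gamma')\Big\}\subset E .
$$

\begin{prop}\label{P:cont}
There is a continuation such that $\cV(\gamma')=E$.
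\end{prop}
\begin{proof}
The space $\cV(\gamma')$ contains $(I+K)E$, so it is closed and of finite codimension. It increases when $\gamma'$ is prolonged. Choose $\gamma'$ for which the codimension is minimal, and assume that it is not $0$. There is then a continuous linear form $\ell\ne0$ on $E$ which vanishes on $\cV(\gamma'')$ for every continuation $\gamma''$ prolonging $\gamma'$.

Along such a $\gamma''$, define a linear form $\ell(t)\neq0$ on $E$ by
$$
\ell(t)(\zeta,\dot\psi)=\ell\big(S(T,t)(\zeta,\dot\psi-B(t)\zeta)\big).
$$
It is continuous in $t$, including at the impulses. On each piece it satisfies $\partial_t\ell(t)=-\ell(t)\circ d\cF(U(t))$. For every even $q\in C_c^\infty(\omega)$ we have, on each piece,
\begin{equation}\label{ann}
\ell(t)(0,q)=0,\qquad\ell(t)\big(d\cF(U(t))(0,q)\big)=0 .
\end{equation}
The first identity expresses that $\ell$ vanishes on $\cV(\gamma'')$, and the second is its derivative.

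Prolong $\gamma'$ by the free solution $U$ on a short interval $(T',T'+\tau)$, and let $t$ belong to this interval. For any even $p\in C_c^\infty(\omega)$, another continuation is obtained by applying the impulse $p$ at time $t$ and letting the liquid evolve freely for a short time. Both continuations give the same $\ell(t)$. Write \eqref{ann} at time $t^+$ for each of them, with $q=p$. Since
$$
d\cF\big(U(t)+(0,p)\big)(0,p)-d\cF(U(t))(0,p)=\big(0,2\cN(\eta(t),p)\big),
$$
we find that $\ell(t)$ annihilates all the pairs $(0,\cN(\eta(t),p)+q)$. By Lemma~\ref{L:dense}, $\ell(t)(0,f)=0$ for every even $f>0$, and hence for every even $f$.

This holds for all $t\in(T',T'+\tau)$. Differentiating in time gives $\ell(t)(G(\eta(t))f,0)=0$. Since $G(\eta(t))$ maps onto the functions of mean zero, $\ell(t)=0$. This is a contradiction.
\end{proof}

\subsection{Local exact controllability}

\begin{prop}\label{P:local}
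Assume that $\omega$ meets every fixed component, and let $T_0>0$. There are $T'<T_0$ and non-empty open sets $\cO,\cO'\subset\cM$ such that every state of $\cO$ is joined to every state of $\cO'$ by a trajectory on $[0,T']$.
\end{prop}
\begin{proof}
Take a sweeping trajectory $\gamma$ of duration $T<T_0$, and the continuation $\gamma'$ given by Proposition~\ref{P:cont}. The parameter $\bp$ now describes the solutions near $\gamma'$. A star indicates that an operator is evaluated at $\gamma'$.

Choose $P_1,\dots,P_k\in\cD(\gamma')$ whose images in $\cV(\gamma')=E$ form a basis of a complement of $(I+K_*)E$. Choose linear forms $\ell_1,\dots,\ell_k$, continuous on $X^0$, which restrict to a basis of the dual of $\ker(I+K_*)$. Extend $\cC w$ by zero and set
$$
\cC'w=\cC w+\sum_i\ell_i(w)P_i,\qquad\Lambda w=\int_0^{T'}S(T,t)\big(0,(\cC'w)(t)\big)\,dt .
$$
Then $\Lambda$ is a smooth tame family, $\Lambda-I$ is of order $-1$, and $\Lambda_*$ is injective.

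Let $r$ be as in \eqref{order} for $\Lambda-I$. We claim that $\|w\|_{X^r}\les\|\Lambda w\|_{X^r}$ uniformly for $\bp$ near $\bp_*$. Otherwise there are $\bp_j\to\bp_*$ and unit vectors $w_j\in E^r$ with $\Lambda_jw_j\to0$. The sequence $(\Lambda_j-I)w_j$ is bounded in $E^{r+1}$, so a subsequence of $w_j$ converges in $E^r$ to some $w\ne0$. The operators $\Lambda_j$ are uniformly bounded and converge to $\Lambda_*$ on smooth vectors. Hence $\Lambda_*w=0$, which is impossible.

Since its index is $0$, the operator $\Lambda$ is invertible on $E^r$, and then on $E$. For $s\ge r$,
$$
\|w\|_{X^s}\le\|\Lambda w\|_{X^s}+C_s\big(\|w\|_{X^{s-1}}+N_s\|w\|_{X^r}\big).
$$
Absorbing the middle term by interpolation, we get $\|w\|_{X^s}\les\|\Lambda w\|_{X^s}+N_s\|\Lambda w\|_{X^r}$. By Theorem~\ref{T:NM}$\,a)$, the family $\Lambda^{-1}$ is smooth tame.

Let $\Xi\in C_c^\infty((0,T')\times\omega)$ be even and equal to $1$ on the supports of all the $\cC'w$. For $u$ smooth and even, let $U$ be the trajectory with initial value $U_0$ whose control is that of $\gamma'$ plus $\Xi u$. The map
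$$
(U_0,u)\mapsto(U_0,U(T'))\in E\times E
$$
is smooth tame near $(\gamma'(0),0)$. In terms of the good unknown, the derivative of $U(T')$ with respect to $u$ has the smooth tame right inverse $\cC'\Lambda^{-1}S(T,T')$. The full derivative is triangular, so it has one too. By Theorem~\ref{T:NM}$\,b)$, the image of the map contains a neighborhood of $(\gamma'(0),\gamma'(T'))$.
\end{proof}

\section{Proof of Theorem~\ref{T:gen}, parts $a)$ and $b)$}\label{S:5}

Apply Proposition~\ref{P:eta} to the segment joining two surfaces. We obtain:
\begin{equation}\label{approx}
\text{from any state, any non-empty open set is reached in an arbitrarily short time.}
\end{equation}

\emph{Proof of $a)$.} Let $\cO_2\subset\cM$ be open and non-empty. By \eqref{approx}, some control of duration less than $T/2$ steers the rest state to $\cO_2$. It also steers a neighborhood $\cO_1$ of the rest state to $\cO_2$. By Proposition~\ref{P:Cauchy}$\,i)$, the free solutions issued from a smaller neighborhood $\cO_0$ stay in $\cO_1$ on $[0,T]$. Go from $U_0$ to $\cO_0$ in a time less than $T/2$, wait as long as needed, and apply the control chosen first, so as to end at time $T$.

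\emph{Proof of $b)$.} Let $\cO,\cO'$ be given by Proposition~\ref{P:local} with $T_0=T/6$, and let $U_0,U_1$ be two states. By \eqref{approx}, we can go from $U_0$ to a point of $\cO$ in a time less than $T/6$.

The equations are reversible: if $(\eta,\psi)(t)$ is a trajectory with control $P(t)$, then $(\eta,-\psi)(-t)$ is a trajectory with control $P(-t)$. Apply \eqref{approx} to the state $(\eta_1,-\psi_1)$ and to the image of $\cO'$ under $\psi\mapsto-\psi$. After reversing time, we obtain a trajectory from a point of $\cO'$ to $U_1$, of duration less than $T/6$.

Proposition~\ref{P:local} joins these two trajectories. So any two states can be joined in a time less than $T/2$. To arrive exactly at time $T$, go from $U_0$ to the rest state, stay there, and then go to $U_1$.\qed

\section{The obstruction at the vertices}\label{S:6}

It remains to prove part $c)$ of Theorem~\ref{T:gen}. Let $F$ be a fixed component which does not meet $\omega$. Every control vanishes near $F$, and particles on $F$ stay on $F$, since $V_j$ is odd in $x_j$ for $j\in J$. We show that finitely many derivatives of a trajectory then control all its derivatives on $F$.

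Fix $U_0$ and a large integer $r$. For $M\ge1$, let $\cK_M$ be the set of trajectories issued from $U_0$ with the following properties:
\begin{itemize}
\item the duration and the number of impulses are at most $M$;
\item the control vanishes where $\dist(x,F)<1/M$;
\item on each piece, $h+\eta\ge1/M$, $a\ge1/M$, and the $C^r$ norm of $U$ in $(t,x)$ is at most $M$.
\end{itemize}
Every trajectory issued from $U_0$ belongs to some $\cK_M$ with $M\in\xN$. We fix $M$. A function attached to these trajectories is said to be \emph{bounded in $H^s$ near $F$} if there is $\varrho>0$ such that its $H^s$ norm on $\{\dist(x,F)<\varrho\}$ is bounded, uniformly in time and in $\cK_M$. For a function defined in the liquid, the norm is taken on the corresponding part of $\Omega(t)$. The radius $\varrho$ may depend on $s$.

\begin{lemm}\label{L:reg}
For every $s$, the following holds:
\begin{equation}\tag{$H_s$}
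\eta\text{ is bounded in }H^s\text{ near }F,\qquad\phi\text{ is bounded in }H^{s+1}\text{ near }F.
\end{equation}
\end{lemm}
\begin{proof}
Impulses do not change $(\eta,\psi)$ near $F$. By local elliptic regularity, bounds of all orders near $F$ for $(\eta,\psi)$ and for $(\eta,\phi)$ are equivalent. As there are at most $M+1$ pieces, it suffices to consider one piece and to assume the bounds of all orders at its initial time.

If $r$ is large enough, $(H_{10})$ holds. We assume $(H_{s-1/2})$ and prove $(H_s)$, where $s=k+\sigma>10$ with $k\in\xN$ and $\sigma\in\{2,5/2\}$. Near $F$, we have $\Pi|_\Sigma=0$ and $\Delta_{x,y}\Pi=-|\nabla^2_{x,y}\phi|^2$. Elliptic regularity in a domain with $H^{s-1/2}$ boundary (see \cite[Chapter 2]{LannesLivre}), localized by cut-off functions, shows that $\Pi$ is bounded in $H^s$ near $F$. Consequently, near $F$:
\begin{itemize}
\item the derivatives of $\eta$ of order less than $k$, and the traces on $\Sigma$ of those of $\phi$ and $\Pi$, are bounded in $H^{\sigma+1/2}$;
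\item the traces of the derivatives of $\phi$ of order $k$ are bounded in $H^\sigma$.
\end{itemize}
Both spaces are algebras.

\emph{Step 1: differentiated equations.} Set $\bn=(-\nabla\eta,1)$ and $\tau_j=(e_j,\partial_j\eta)$. For a function $u$ in the liquid and $\alpha\in\xN^d$, let $\sD^\alpha u$ be the trace on $\Sigma$ of the differential of $u$ of order $|\alpha|$, evaluated on the vectors $\tau_j$, each repeated $\alpha_j$ times. For $|\alpha|=k$, the chain rule gives
$$
\partial_x^\alpha(u|_\Sigma)=\sD^\alpha u+(\partial_yu)|_\Sigma\,\partial_x^\alpha\eta+\cdots,
$$
where the dots stand for a polynomial in the derivatives of $\eta$ and $u$ of order less than $k$. Apply $\partial_x^\alpha$ to the equations $\partial_t\eta=\bn\cdot\nabla_{x,y}\phi|_\Sigma$ and $\Pi|_\Sigma=0$. Recall \eqref{Pi}, and that the trace of $(\partial_t+\nabla_{x,y}\phi\cdot\nabla_{x,y})u$ is $D_t(u|_\Sigma)$. With $\zeta_\alpha=\partial_x^\alpha\eta$ and $\varphi_\alpha=\sD^\alpha\phi$, we obtain near $F$
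\begin{equation}\label{diff}
D_t\zeta_\alpha-\bn\cdot\sD^\alpha\nabla_{x,y}\phi=R_1,\qquad D_t\varphi_\alpha+a\zeta_\alpha=R_2 .
\end{equation}
Here $R_1$ is affine in $\nabla^k\eta$, with coefficients bounded in $H^\sigma$ near $F$. Similarly $R_2$ is affine in $\nabla_{x,y}^k\phi|_\Sigma$, with coefficients bounded in $H^{\sigma+1/2}$ near $F$.

Let $\chi$ solve $D_t\chi=0$, with a fixed initial value equal to $1$ near $F$ and supported very close to $F$. The flow changes the distance to $F$ by a bounded factor. So $\chi(t)$ is supported where the above bounds hold, and it equals $1$ on a uniform neighborhood of $F$. Set
$$
w_\alpha=\chi\,(\zeta_\alpha,\varphi_\alpha),\qquad e(t)=\sum_{|\alpha|=k}\|w_\alpha(t)\|_{X^\sigma}.
$$

\emph{Step 2: normal derivatives.} Let $u$ be harmonic in the liquid. Let $c=c(x)$ be bounded in $C^{10}$ and supported in $\supp\chi$. For $2\le\mu\le4$,
\begin{equation}\label{localDN}
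\big\|c\,\bn\cdot\nabla_{x,y}u|_\Sigma-G(c\,u|_\Sigma)\big\|_{H^\mu}\les\|u\|_{H^{\mu+1/2}},
\end{equation}
where the last norm is taken near $F$. Indeed, multiply $cu$ by a cut-off function of $y$ equal to $1$ near $\Sigma$ and to $0$ near the bottom. The Laplacian of the product involves only $u$ and $\nabla_{x,y}u$. So the difference between this product and the harmonic extension of $c\,u|_\Sigma$ is bounded in $H^{\mu+3/2}$ by the right-hand side of \eqref{localDN}. It remains to take its normal derivative.

The coefficients of $\sD^\alpha$ are polynomials in $\nabla\eta$. Applying \eqref{localDN} to the derivatives of $\phi$, we get for $|\alpha|=k$ and $|\beta|=k-1$
\begin{alignat}{2}
\chi\,\bn\cdot\sD^\alpha\nabla_{x,y}\phi&=G(\chi\varphi_\alpha)+O(1)&&\quad\text{in }H^\sigma,\label{nk}\\
\chi\,\bn\cdot\sD^\beta\nabla_{x,y}\phi&=G(\chi\sD^\beta\phi)+O(1)&&\quad\text{in }H^{\sigma+1}.\label{nk1}
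\end{alignat}
Also $\partial_j(\chi\sD^\beta\phi)=\chi\varphi_{\beta+e_j}+O(1)$ in $H^{\sigma+1}$. Hence the left-hand side of \eqref{nk1} is $O(1+e)$ in $H^{\sigma+1/2}$.

Since $\phi$ is harmonic, the symmetric tensor $\nabla^k_{x,y}\phi$ is trace-free. In the basis $(\tau_1,\dots,\tau_d,\bn)$, a pair of arguments $\bn$ can thus be exchanged for pairs of tangent vectors, with coefficients depending smoothly on $\nabla\eta$. The components with at most one $\bn$ have just been estimated. Therefore
\begin{equation}\label{full}
\big\|\chi\nabla^k_{x,y}\phi|_\Sigma\big\|_{H^{\sigma+1/2}}\les1+e .
\end{equation}

\emph{Step 3: energy estimate.} By \eqref{diff}, \eqref{nk} and \eqref{full}, we have $\|\cL w_\alpha\|_{X^\sigma}\les1+e$. Since $\sigma\le3$, the last assertion of Proposition~\ref{P:linear} bounds the propagator on $X^\sigma$ in terms of $M$, provided that $r$ is large enough. This condition on $r$ does not depend on $k$. By Gronwall's lemma, $e$ is bounded. This gives the bound for $\eta$ in $(H_s)$. By \eqref{full} and local elliptic regularity, the harmonic functions $\nabla^k_{x,y}\phi$ are bounded in $H^{\sigma+1}$ near $F$, which is the bound for $\phi$.
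\end{proof}

Choose $x_0\in F$ whose first coordinate is $0$ or $L_1$. By Lemma~\ref{L:reg}, there are constants $C_{k,M}$ such that the final states of the trajectories of $\cK_M$ lie in the closed set
$$
\big\{(\eta,\psi)\in\cM\ :\ |\partial_{x_1}^k\eta(x_0)|\le C_{k,M}\text{ for all }k\big\}.
$$
This set has empty interior. Indeed, for even $k$, the perturbation $n^{1/2-k}\cos(\pi nx_1/L_1)$ tends to $0$ in $C^{k-1}$ as $n\to\infty$, while its derivative of order $k$ at $x_0$ is unbounded. The reachable states are contained in the union of these sets over $M\in\xN$. This proves part $c)$ and completes the proof of Theorem~\ref{T:gen}.\qed

\end{document}
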